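\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\setenumerate[1]{label=\upshape(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bx}{\mathbf x}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\pen}{\operatorname{pen}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\near}{\operatorname{near}}
\newcommand{\one}{\mathbf 1}

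\begin{document}

\title[Turbulent crystals]{Turbulent crystals at positive temperature:\\ nearest-neighbor interactions and interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer Ruelle's question on the existence of turbulent crystals for finite-range lattice interactions. We give a nearest-neighbor model on $\Z^3$ with six spin values whose only periodic Gibbs state is weakly mixing and not extremal. The model therefore forces long-range order without any Bragg peak. More generally, almost every irreducible interval exchange transformation is the action of translations on the pure phases of such a model. Turbulence occurs for a set of compositions that is not Lebesgue null.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the kinds of long-range order that a short-range interaction can impose at positive temperature.

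A translation-invariant Gibbs state is a mixture of \emph{pure phases}, that is, of extremal Gibbs states, and translations permute these phases. In a crystal they are permuted periodically. In a quasicrystal they are permuted like the points of a compact group under a rotation. In both cases the action has eigenvalues, which appear in diffraction as Bragg peaks. In 1982, Ruelle \cite{Ru82} asked whether equilibrium states at nonzero temperature can instead be \emph{turbulent crystals}, for which this action has continuous spectrum. We show that they can, and that the eigenvalues can be absent altogether.

\begin{theorem*}[Existence of turbulent crystals]
There is a translation-invariant, real-valued, nearest-neighbor interaction on $\Z^3$ with six spin values for which the following hold at temperature one:
\begin{enumerate}
\item There is exactly one periodic Gibbs state $\mu$, and it is translation invariant.
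\item The state $\mu$ is not extremal. It is a mixture of uncountably many pure phases, none of them periodic.
\item The action of $\Z^3$ on $\mu$ is weakly mixing. In particular, no local observable has a Bragg peak at a nonzero wave vector.
\end{enumerate}
\end{theorem*}

This is Theorem~\ref{t:B} for the permutation $(3,2,1)$. Statement~(i) is essential. A stack of uncoupled Ising planes with independent signs is a weakly mixing, non-extremal Gibbs state, but the same model also has ordinary crystalline states. In our model the interaction leaves no alternative to turbulence.

\subsection{Backgrounds}

Aperiodic tilings provide finite-range models without periodic ground states \cite{Ra85,Mi97}. At positive temperature, van Enter and Mi\k{e}kisz \cite{EM90} obtained Thue--Morse order from a summable interaction of infinite range. Van Enter, Mi\k{e}kisz, and Zahradn\'ik \cite{EMZ98} then obtained Thue--Morse stackings of ferromagnetic layers in $\Z^3$ from exponentially decaying interactions, using the stratified Pirogov--Sinai theory of Holick\'y and Zahradn\'ik \cite{HZ97}. That is the earlier work closest to ours.

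For finite range, non-periodic Gibbs states can be derived from the hierarchical cellular automata of G\'acs \cite{Ga01}, and Taati has announced a four-dimensional quasicrystal built from cellular automata and tilings. The structures behind all these examples have eigenvalues; the Thue--Morse system, for instance, has all the dyadic ones. We know of no earlier finite-range model that forces order with no eigenvalue at positive temperature.

\subsection{Interval exchanges as equilibrium states}

Fix $k\geq2$, the set of \emph{colors} $\cA\coloneqq\{1,\dots,k\}$, and a permutation $\pi$ of $\cA$ that is irreducible, meaning that it preserves no set $\{1,\dots,i\}$ with $i<k$. Fix an integer $n_*>k$ and put
\[
\Delta\coloneqq\Bigl\{\alpha\in\R^k:\ \sum\alpha_a=1,\ \alpha_a>1/n_*\text{ for all }a\Bigr\}.
\]
For $\alpha\in\Delta$, cut $[0,1)$ into consecutive half-open intervals $I_1,\dots,I_k$ of lengths $\alpha_1,\dots,\alpha_k$. The \emph{interval exchange} $T=T_\alpha$ translates them so that $I_a$ lands in position $\pi(a)$. The \emph{coding} of $z$ is the sequence $\bx\in\cA^\Z$ with $T^tz\in I_{\bx_t}$. We write $\nu_\alpha$ for its law when $z$ is uniform.

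The spin at $v\in\Z^3$ is $\xi_v=(\sigma_v,\tau_v)\in\cA\times\{0,1\}$. The model has parameters $\rho,\lambda,J>0$ and chemical potentials $p(1),\dots,p(k-1)$, with $p(k)\coloneqq0$. Put
\[
b_a\coloneqq\pi(a)/k,\qquad c_a\coloneqq a/k,\qquad \eta_v\coloneqq(\tau_v-\rho)\big/\sqrt{\rho(1-\rho)}.
\]
The Boltzmann weight, with the temperature absorbed in the couplings, is
\begin{equation}\label{eq:model}
\prod_v e^{p(\sigma_v)}\rho^{\tau_v}(1-\rho)^{1-\tau_v}\ \prod_v\prod_{i=1}^2e^{-J\one[\sigma_v\neq\sigma_{v+e_i}]}\ \prod_v\bigl(1+\lambda(\eta_v+b_{\sigma_v})(\eta_{v+e_3}+c_{\sigma_{v+e_3}})\bigr).
\end{equation}
We always take $\rho\leq10^{-4}$ and $\lambda\leq\rho/100$. The factors of the last product then lie in $[0.96,1.04]$, so \eqref{eq:model} comes from a real-valued nearest-neighbor interaction.

\emph{Throughout the article, $\rho$ is sufficiently small in terms of $\pi$ and $n_*$, then $\lambda$ is sufficiently small, and then $J$ is sufficiently large.} None of these choices depends on $\alpha$.

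\begin{thmx}[Realization of interval exchanges]\label{t:A}
Let $\alpha\in\Delta$ have rationally independent coordinates, and let $T_\alpha$ be uniquely ergodic. Then there exists $p\in[-1,1]^{k-1}$ for which the following hold:
\begin{enumerate}
\item The model \eqref{eq:model} has exactly one translation-invariant Gibbs state $\mu$.
\item There is a measurable map $\xi\mapsto\bx\in\cA^\Z$ with law $\nu_\alpha$ that generates the tail $\sigma$-algebra modulo $\mu$. Horizontal translations fix $\bx$, and the vertical translation shifts it.
\item For each local function $f$, the covariance of $f-\mu(f\mid\bx)$ with its translate by $v$ is $O(|v|^{-4})$.
\end{enumerate}
\end{thmx}

Almost every $T_\alpha$ is uniquely ergodic \cite{Ma82,Ve82}. Call $\pi$ a \emph{rotation} if $\pi(a)-a$ is constant modulo $k$. If $\pi$ is not a rotation, then almost every $T_\alpha$ is weakly mixing \cite{AF07}; for $\pi=(3,2,1)$ this goes back to \cite{KS67}. The \emph{diffraction measure} of a function $f$ is its spectral measure on $(\R/\Z)^3$.

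\begin{thmx}[Turbulence]\label{t:B}
In Theorem~\ref{t:A}, assume also that $T_\alpha$ is weakly mixing. Then the following hold:
\begin{enumerate}
\item The state $\mu$ is the only periodic Gibbs state. Its extremal decomposition has no atoms, and no pure phase of the model is periodic.
\item The action of $\Z^3$ on $\mu$ is weakly mixing.
\item For each color $a$, the diffraction measure of $\one[\sigma_0=a]$ is the sum of an atom at $0$, a measure with continuous density, and a nonzero atomless measure carried by the vertical axis.
\end{enumerate}
\end{thmx}

The chemical potentials above are tuned to $\alpha$, and we do not claim that turbulence persists when they are varied. At fixed composition, however, turbulence is not exceptional. The \emph{composition} of $\mu$ is the vector $(\mu(\sigma_0=a))_{a<k}$.

\begin{thmx}[Abundance of turbulent compositions]\label{t:C}
Let $\pi$ not be a rotation, and fix $\rho,\lambda,J$ as above. The compositions of the states given by Theorem~\ref{t:B} form a subset of $\R^{k-1}$ of positive outer Lebesgue measure.
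\end{thmx}

\subsection{Overview of proofs}

For large $J$, each horizontal layer is almost monochromatic. The problem is to find the \emph{stacking}, that is, the sequence of colors of the layers. Competing stackings differ in free energy by arbitrarily small amounts, so thermal fluctuations of every size must be taken into account.

\begin{enumerate}[leftmargin=4.5em]
\item[\textbf{Part a:}] \emph{Twist.} We make the vertical couplings independent complex variables. The free energy of a stack then factorizes to first order in each of them. A renewal argument of Ornstein--Zernike type (cf.~\cite{CIV03}) turns this into a twist inequality at all distances.

\item[\textbf{Part b:}] \emph{Sub-action.} From the twist we build a sub-action adapted to $T$. It shows that the codings of $T$ are the optimal stackings as soon as $k-1$ numbers vanish. The use of twist to obtain ordered optimizers comes from Aubry--Mather theory and ergodic optimization \cite{AL83,BM02,LOT15}.

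\item[\textbf{Part c:}] \emph{Erasing islands.} We sum over defects one scale at a time and check that the factorization survives. Summing out contours by recoloring is taken from \cite{HZ97}, and the geometry of isolated islands from \cite{FS82,Ga01,DRS12}. Brouwer's theorem then tunes the $k-1$ numbers to zero.

\item[\textbf{Part d:}] \emph{Gibbs states.} The resulting bounds pass to every invariant Gibbs state. Disagreement percolation \cite{Be93} gives uniqueness, the tail, and the decay of correlations. Applied to two different values of $\alpha$, it gives Theorem~\ref{t:C}.
\end{enumerate}

\subsection{Organization of the article}

Section~\ref{s:twist} contains Parts~a and~b. Section~\ref{s:islands} contains Part~c. Theorems~\ref{t:A}, \ref{t:B}, and~\ref{t:C} are proved in Section~\ref{s:gibbs}.

\subsection{Notation}

A site is $v=(u,t)$, where $u$ is its \emph{column} and $t$ is its \emph{layer}. Distances are taken in the supremum norm. We set
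\[
r\coloneqq e^{-70},\qquad\beta\coloneqq4k\lambda,\qquad\theta\coloneqq J^{1/4}.
\]
Constants in $O(\lambda)$ and $O(\rho)$ depend only on $k$. The constants $C,c>0$ may depend on $k,n_*,\lambda$, but not on $\theta,\alpha,p$, the scale, or the volume.

A \emph{past} is a sequence $x=\dots x_{-2}x_{-1}$ of colors, and $x_{-m}$ is its letter at \emph{depth} $m$. A \emph{future} is a sequence $y=y_0y_1\dots$ of colors. Futures are ordered lexicographically. Pasts are ordered lexicographically starting from $x_{-1}$, with the letters ordered by their values under $\pi$. Both orders are written $\prec$. Deleting the first or the last letter of a word $w$ gives ${}^-w$ or $w^-$, respectively.

Until Subsection~\ref{ss:comp}, $\alpha$ is fixed and is as in Theorem~\ref{t:A}. By Keane's theorem \cite{Ke75}, $T$ is minimal and has \emph{no connection}: the forward orbit of an endpoint in $(0,1)$ of an interval $T(I_a)$ contains no endpoint in $(0,1)$ of an interval $I_{a'}$. For general facts on Gibbs states we refer to \cite{Ge11}.

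\section{Twist and sub-actions for stackings}\label{s:twist}

In this section, we isolate the properties of the free energy per column that we will need, and we deduce from them which stackings are optimal. Larger values of the energies below are more favorable.

\subsection{The twist inequality}

\begin{definition}[Stack energy]\label{d:stack}
A \emph{stack energy} assigns to each nonempty word $w$ a function $E(w)$ of variables $s_t$, one between each two consecutive letters. This function is analytic for $|s_t|\leq r$ and real when all $s_t=\lambda$. We put $E(\emptyset)\coloneqq0$ and require the following:
\begin{enumerate}
\item For $|w|\geq2$, the function $\varphi(w)\coloneqq E(w)-E({}^-w)-E(w^-)+E({}^-w^-)$ satisfies $|\varphi(w)|\leq2$.
\item There are analytic functions $M^\uparrow(w)$ and $M^\downarrow(w)$ such that, if $s_t$ is the variable between $w$ and $w'$, then
\[
E(ww')=E(w)+E(w')+s_tM^\uparrow(w)M^\downarrow(w')+O(s_t^2).
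\]
\item For letters, $E(a)=p(a)$, $M^\uparrow(a)=b_a$, and $M^\downarrow(a)=c_a$. The coefficient of $s_1s_2$ in $E(aa'a'')$ is $b_ac_{a''}$.
\end{enumerate}
\end{definition}

Thus $E(w)$ is the sum of $p$ over the letters of $w$ and of $\varphi$ over its subintervals of length at least two. With all $s_t=\lambda$, define
\[
\cJ(x,y)\coloneqq\sum_{m,n\geq1}\varphi(x_{-m}\dots x_{-1}y_0\dots y_{n-1}),\qquad
\psi(xa)\coloneqq p(a)+\sum_{m\geq1}\varphi(x_{-m}\dots x_{-1}a).
\]

\begin{lemma}[Twist]\label{l:twist}
With all $s_t=\lambda$, every stack energy satisfies $|\varphi(w)|\leq(2\lambda)^{|w|-1}$. Moreover, let $x\prec x'$ first differ at depth $m$, and let $y\prec y'$ first differ at their $n$-th letter. Then
\[
k^{-2}(\lambda/2)^{m+n-1}\leq\cJ(x,y)+\cJ(x',y')-\cJ(x,y')-\cJ(x',y)\leq(2\lambda)^{m+n-1}.
\]
\end{lemma}

\begin{proof}
Set $M^\uparrow(\emptyset)=M^\downarrow(\emptyset)=0$. By Definition~\ref{d:stack}~(ii),
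\[
\varphi(ww')=s_t\bigl(M^\uparrow(w)-M^\uparrow({}^-w)\bigr)\bigl(M^\downarrow(w')-M^\downarrow(w'^-)\bigr)+O(s_t^2).
\]
Hence $Q(w)\coloneqq\varphi(w)/\prod s_t$ is analytic and bounded by $2r^{1-|w|}$. It also satisfies
\[
Q(ww')|_{s_t=0}=Q^\uparrow(w)Q^\downarrow(w'),
\]
where $Q^\uparrow(a)=b_a$ and $Q^\downarrow(a)=c_a$.

Let $a_*\coloneqq\pi^{-1}(k)$, so that $b_{a_*}=c_k=1$. Then $Q^\uparrow(w)$ is $Q(wk)$ with its last variable set to zero, and $Q^\downarrow(w)$ is $Q(a_*w)$ with its first variable set to zero. Let $Q^\circ(w)$ be $Q(a_*wk)$ with both of these variables set to zero. By Definition~\ref{d:stack}~(iii), $Q^\circ(a)=1$ for every letter $a$. Applying the factorization repeatedly, we find that setting to zero the variables between the factors of $w=w_1\cdots w_n$, $n\geq2$, turns $Q(w)$ into
\[
Q^\uparrow(w_1)Q^\circ(w_2)\cdots Q^\circ(w_{n-1})Q^\downarrow(w_n).
\]

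Let $\mathrm{ev}_t$ denote evaluation at $s_t=0$. Apply $\prod_t(\mathrm{id}-\mathrm{ev}_t)$, over the variables inside $w$, to $Q,Q^\uparrow,Q^\circ,Q^\downarrow$. Evaluate the results at $s_t=\lambda$ and call them $K,K^\uparrow,K^\circ,K^\downarrow$. If $|w|=i+1\geq2$, the Schwarz lemma in each variable bounds these four numbers by
\[
2r^{-i-2}\,2^i(\lambda/r)^i\leq\zeta^i,\qquad\zeta\coloneqq4\lambda r^{-4}.
\]

Let $G(w)$ be the sum of $\prod K^\circ(w_i)$ over all factorizations of $w$ into nonempty words, with $G(\emptyset)=1$. We claim that $G>0$, and that deleting an end letter changes $G$ by a factor in $[1/2,2]$. Indeed, sorting the factorizations of $wa$ by their last factor and using induction on the length gives
\[
|G(wa)-G(w)|\leq\sum_{i\geq1}(2\zeta)^iG(w).
\]
The other end is treated in the same way.

Now write $\mathrm{id}=\mathrm{ev}_t+(\mathrm{id}-\mathrm{ev}_t)$ in each variable. At $s_t=\lambda$ we obtain
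\[
Q(awa')=K(awa')+\sum_{w=w_1w_2w_3}K^\uparrow(aw_1)G(w_2)K^\downarrow(w_3a'),
\]
where the $w_i$ may be empty. By the claim,
\begin{equation}\label{eq:phi}
\varphi(awa')=\lambda^{|w|+1}G(w)\bigl(b_ac_{a'}+O(\lambda)\bigr).
\end{equation}
This gives the first assertion.

For the second, let $w$ be the common middle word, of length $m+n-2$. Only the intervals that contain $w$ and both adjacent letters contribute to the alternating sum. By \eqref{eq:phi} and the claim, this sum equals
\[
\lambda^{m+n-1}G(w)\bigl((b_{x'_{-m}}-b_{x_{-m}})(c_{y'_{n-1}}-c_{y_{n-1}})+O(\lambda)\bigr).
\]
The product of differences lies in $[k^{-2},1]$, and $2^{-|w|}\leq G(w)\leq2^{|w|}$.
\end{proof}

\subsection{A sub-action adapted to the interval exchange}

Let $P(z)$ and $Y(z)$ be the past and the future of the coding of $z$. Both are nondecreasing in $z$, and both are injective because $T$ is minimal.

A \emph{gap} $\fg$ is a pair of consecutive pasts $x^-\prec x^+$. Its depth is the first depth at which they differ, so there are fewer than $k^m$ gaps of depth $m$. Appending a letter $a$ gives a gap $\fg a$. We write $\nabla_\fg h\coloneqq h(x^+)-h(x^-)$, and
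\[
z(\fg)\coloneqq\sup\{z:P(z)\preceq x^-\}\in[0,1],\qquad\sup\emptyset\coloneqq0.
\]
Let $\overline T_a$ be the nearest-point projection onto $\overline{I_a}$, followed by the translation $T|_{I_a}$. The definitions give
\begin{equation}\label{eq:clamp}
z(\fg a)=\overline T_a(z(\fg)).
\end{equation}
Since there is no connection, $P$ is continuous at each endpoint of an interval $I_a$ that lies in $(0,1)$. Hence $z(\fg)$ is never such an endpoint.

\begin{definition}[Depth of an error]
A gap $\fg$ is \emph{$a$-external} if $z(\fg)\notin\operatorname{int}I_a$. Choose $z_a\in\operatorname{int}I_a$. We define $\dep(xa)$ as the least depth of an $a$-external gap between $x$ and $P(z_a)$, and as $\infty$ if there is no such gap.
\end{definition}

This does not depend on $z_a$ or on any energy. Whether $\dep(xa)\leq n$ is decided by the last $n+1$ letters of $xa$.

\begin{lemma}[Sequences without errors]\label{l:support}
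The measure $\nu_\alpha$ is the only shift-invariant probability measure on $\cA^\Z$ under which the past has $\dep=\infty$ almost surely.
\end{lemma}

\begin{proof}
If $z\in\operatorname{int}I_a$, then $\dep(P(z)a)=\infty$. So $\nu_\alpha$ has the stated property.

Conversely, put $z(x)\coloneqq\sup\{z:P(z)\preceq x\}$. As in \eqref{eq:clamp}, $z(xa)=\overline T_a(z(x))$. If $z(x)\notin\overline{I_a}$, take two points strictly between $z(x)$ and $I_a$. A gap between their pasts shows that $\dep(xa)<\infty$.

Thus a sequence $\bx$ without errors determines points $z_t\in\overline{I_{\bx_t}}$ with $z_{t+1}=\overline T_{\bx_t}(z_t)$. Suppose that $z_t$ is an endpoint of $I_{\bx_t}$. Since $\pi(1)\neq1$ and $\pi(k)\neq k$, one of $z_{t+1},z_{t+2}$ is an endpoint in $(0,1)$ of an image interval. From then on no endpoint of an interval $I_a$ is met, as there is no connection. By stationarity, endpoints are almost surely never met. So $\bx$ is the coding of $z_0$, and the law of $z_0$ is $T$-invariant. It is therefore Lebesgue measure.
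\end{proof}

\begin{prop}[Sub-action]\label{p:sub}
For each stack energy there are numbers $\kappa_a$ and functions $V$ and $\pen$ on pasts such that the following hold:
\begin{enumerate}
\item $\psi(xa)+V(xa)-V(x)=\kappa_a-\pen(xa)$.
\item $c(\lambda/2)^{\dep}\leq\pen\leq C\beta^{\dep}$.
\item $|V(x)-V(x')|\leq C\beta^n$ whenever $x$ and $x'$ share their last $n\geq0$ letters.
\item $\kappa_a=p(a)+O(\lambda)$. For two stack energies with the same $p$, we have $|\kappa_a-\tilde\kappa_a|\leq C\sup_{w,s}|\varphi(w)-\tilde\varphi(w)|$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $Y_\fg\coloneqq Y(z(\fg))$ if $0<z(\fg)<1$. Put $Y_\fg\coloneqq111\dots$ if $z(\fg)=0$, and $Y_\fg\coloneqq kkk\dots$ if $z(\fg)=1$. Define
\[
V(x)\coloneqq\sum_{\fg\text{ to the left of }x}\nabla_\fg\cJ(\cdot,Y_\fg),\qquad D_a(x)\coloneqq V(x)-\psi(xa)-V(xa).
\]
By Lemma~\ref{l:twist}, the gaps of depth $m$ contribute at most $C\beta^m$ in total to $V$. This proves (iii).

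The increment of $D_a$ between two pasts is the sum of $\nabla_\fg D_a$ over the gaps between them. For the two terms with $V$ this holds by definition. For $\psi$ it holds because the total oscillation of $\psi$ on the $k^m$ cylinders of depth $m$ tends to zero. Moreover, $\cJ(x,ay)-\psi(xa)-\cJ(xa,y)$ does not depend on $x$. Therefore
\[
\nabla_\fg D_a=\nabla_\fg\cJ(\cdot,Y_\fg)-\nabla_\fg\cJ(\cdot,aY_{\fg a}).
\]

If $z(\fg)\in\operatorname{int}I_a$, then $Y_\fg=aY_{\fg a}$ by \eqref{eq:clamp}, and so $\nabla_\fg D_a=0$.

Suppose that $z(\fg)$ lies to the right of $\operatorname{int}I_a$. If $a<k$, then $Y_\fg$ begins with a letter larger than $a$. If $a=k$, then $Y_\fg=kkk\dots$, while $z(\fg k)\in(0,1)$. As $T$ moves $I_k$ to the left by more than $1/n_*$, the first $n_*$ letters of $Y_{\fg k}$ are not all $k$. In both cases $Y_\fg\succ aY_{\fg a}$, with a difference among the first $n_*+1$ letters. For a gap of depth $m$, Lemma~\ref{l:twist} now gives
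\[
c(\lambda/2)^m\leq\nabla_\fg D_a\leq(2\lambda)^m.
\]
If $z(\fg)$ lies to the left of $\operatorname{int}I_a$, the same bounds hold for $-\nabla_\fg D_a$. Here we use that $z(\fg)$ is not the left endpoint of $I_a$ when $a>1$.

Statements (i) and (ii) follow with $\kappa_a\coloneqq-D_a(P(z_a))$ and $\pen(xa)\coloneqq D_a(x)+\kappa_a$.

Finally, $\kappa_a-p(a)$ is linear in the values of $\varphi$ at $s_t=\lambda$. It is bounded by an absolute multiple of $\sum_{n\geq2}(2k)^n\max_{|w|=n}|\varphi(w)|$. By the Schwarz lemma, the value of $\varphi(w)$ at $s_t=\lambda$ is at most $(\lambda/r)^{|w|-1}$ times its supremum over $s$. The same is true of $\varphi(w)-\tilde\varphi(w)$. This proves (iv).
\end{proof}

We call $\Theta\coloneqq(\kappa_a-\kappa_k)_{a<k}$ the \emph{detuning} of the stack energy.

Fix a past $x^0$, and for a word $w$ write $\pen_t(w)\coloneqq\pen(x^0w_1\dots w_t)$. The sum $\sum_t\psi(x^0w_1\dots w_t)$ differs from $E(w)$ by the terms $\varphi$ that straddle the junction with $x^0$. So Proposition~\ref{p:sub} gives, at $s_t=\lambda$,
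\begin{equation}\label{eq:word}
E(w)=\sum_t\kappa_{w_t}-\sum_t\pen_t(w)+B(w).
\end{equation}
Here $|B|\leq C$. Moreover, $|B(w)-B(w')|\leq C\beta^n$ if $w$ and $w'$ have equal length and share their first $n$ and their last $n$ letters.

\section{Erasing islands}\label{s:islands}

In this section, we sum over thermal defects in finite volume. Subsection~\ref{ss:geom} sets up the geometry. Subsection~\ref{ss:eff} states the inductive construction and deduces the estimates needed later. The construction is carried out in Subsections~\ref{ss:peierls} and~\ref{ss:step}.

Let $\T\coloneqq(\Z/L\Z)^2$. A \emph{slab} is a set $\T\times I$, where $I\subset\Z$ is a finite interval. For a coloring $\sigma$, let $e(\sigma)$ be the number of horizontal edges whose ends have different colors. Let $W(\sigma)$ be the set of ends of these edges; we call them \emph{wall sites}. Then $e(\sigma)\geq|W(\sigma)|/2$. We write $\sigma_u$ for the word in column $u$, and $\pen_{(u,t)}(\sigma)\coloneqq\pen_t(\sigma_u)$.

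\subsection{Islands and their mass}\label{ss:geom}

For $j\geq0$, put
\[
\ell_j\coloneqq\exp\bigl(\theta(5/4)^j\bigr),\qquad H_j\coloneqq\theta^2(3/2)^j,\qquad d_j\coloneqq2^{j+1}\ell_j,\qquad\varepsilon_{j+1}\coloneqq\ell_{j+1}^{-30},
\]
and $\varepsilon_0\coloneqq1$. Let $n_j$ be the least integer with $\beta^{n_j}\leq\ell_j^{-2.1}$. We take $\lambda$ so small that $\lambda/2\geq\beta^{23/21}$. For large $\theta$ and all $j$,
\begin{equation}\label{eq:scales}
(\lambda/2)^{n_j}\geq c\,\ell_j^{-2.3},\qquad n_j+1\leq H_j/2,\qquad J4^{j+2}H_j\leq\ell_j^{0.01}.
\end{equation}
Let $j_L$ be the largest $j$ with $100\ell_j\leq L$. On a slab we erase only at scales $j<j_L$.

Two sites are \emph{$j$-adjacent} if they are within $\ell_j$ horizontally and within $H_j$ vertically. A \emph{$j$-candidate} of a set $W$ is a subset $\gamma$ with $|\gamma|<2^{j+1}$ that is both a $j$-component and a $(j+1)$-component of $W$. We attach the following objects to it:
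\begin{itemize}
\item its \emph{root}, the lexicographically first site of $\gamma$;
\item the smallest box $Q(\gamma)$ containing $\gamma$, with layers $[t_1,t_2]$;
\item the box $N(\gamma)$, obtained by enlarging $Q(\gamma)$ by $\ell_{j+1}/2$ horizontally and by $H_j/2$ vertically;
\item its \emph{skeleton}, the sites of the root column whose layers are within $H_{j+1}+1$ of $[t_1,t_2]$.
\end{itemize}

Each site of $Q(\gamma)$ is within $d_j$ horizontally and $H_j/2$ vertically of a site of $\gamma$. Since $H_{j+1}=3H_j/2$ and $2d_j\leq\ell_{j+1}/2$, we get two facts:
\begin{enumerate}
\item[(G1)] Every site of $N(\gamma)$ is $(j+1)$-adjacent to a site of $\gamma$.
\item[(G2)] If $\gamma'$ is an $i$-candidate disjoint from $\gamma$, with $i\leq j$, then $N(\gamma')\cap Q(\gamma)=\emptyset$.
\end{enumerate}

Let $\gamma$ be a $j$-candidate of $W(\sigma)$ whose skeleton lies in the slab. By (G1), $\sigma$ is constant on each layer of $N(\gamma)\setminus Q(\gamma)$. These constants form the \emph{background word} of $\gamma$. We call $\gamma$ \emph{frozen} if this word has $\dep\leq n_j$ at some layer in $[t_1,t_2+H_j/2]$. By \eqref{eq:scales}, the word is long enough to decide this. Otherwise we call $\gamma$ a \emph{$j$-island}.

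To \emph{erase} an island is to recolor $Q(\gamma)$ by the background word. This removes exactly $\gamma$ from $W(\sigma)$. Let $\Omega_j$ be the set of colorings with no $i$-island for any $i<j$. By (G2), the $j$-islands can be erased simultaneously, and doing so changes neither the other candidates of scale at most $j$ nor their backgrounds. Thus erasing maps $\Omega_j$ into $\Omega_{j+1}$. Starting from $\sigma^0\coloneqq\sigma$, we obtain colorings $\sigma^j\in\Omega_j$. The same definitions apply on $\Z^3$, and the color $\sigma^j_v$ is a local function of $\sigma$.

The \emph{mass} of a finite $j$-connected set $\gamma$ is
\[
\fm_j(\gamma)\coloneqq|\gamma|+\sum_{i<j}2^{i+1}\,\#\{i\text{-candidates of }\gamma\}.
\]

\begin{lemma}[Mass controls entropy]\label{l:mass}
Each finite $j$-connected set $\gamma$ has $\fm_j(\gamma)\geq2^j$ and height at most $7\theta^2\fm_j(\gamma)$. For each site $v$, summing over such sets gives
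\[
\sum_{\gamma\ni v}k^{|\gamma|}e^{-7\theta^2\fm_j(\gamma)}\leq1.
\]
\end{lemma}

\begin{proof}
An $(i+1)$-connected set either has at least two $i$-components, or has at least $2^{i+1}$ sites, or is its own $i$-candidate. Induction gives $\fm_i\geq2^i$. Hence $\gamma$ has at most $2^{-i}\fm_j(\gamma)$ components at each scale $i\leq j$.

Build a spanning tree of $\gamma$ by using $0$-adjacent pairs first, then $1$-adjacent pairs, and so on. Charge $H_0$ for one initial site and $H_i$ for each edge of scale $i$. The total charge bounds the height, and it is at most
\[
\theta^2\fm_j(\gamma)\Bigl(1+\sum_{i\geq1}(3/2)^i2^{1-i}\Bigr)=7\theta^2\fm_j(\gamma).
\]
There are at most $4^n$ rooted plane trees with $n$ vertices. So the sum in the statement is at most
\[
\sum_{n\geq1}(4k)^ne^{-H_0}\Bigl(\sum_{i\geq0}(2\ell_i+1)^2(2H_i+1)e^{-H_i}\Bigr)^{n-1}\leq1.\qedhere
\]
\end{proof}

\begin{lemma}[Penalties pay for frozen candidates]\label{l:frozen}
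Fix a stack energy. For each $i$, let $\mathcal F_i$ be a family of frozen $i$-candidates of $\sigma$. For each of them choose a layer witnessing that it is frozen, and take the sites of $N(\gamma)\setminus Q(\gamma)$ in that layer. If $Z$ is the union of all these sets, then
\[
\sum_{v\in Z}\pen_v(\sigma)\geq J\sum_i2^{i+1}|\mathcal F_i|.
\]
\end{lemma}

\begin{proof}
The set chosen for $\gamma\in\mathcal F_i$ has at least $\ell_i^{2.5}/2$ sites. By Proposition~\ref{p:sub}~(ii) and \eqref{eq:scales}, its total penalty is at least $c\,\ell_i^{0.2}\geq8J4^{i+1}$.

A site $v$ lies in at most eight of the boxes $N(\gamma)$, $\gamma\in\mathcal F_i$. Indeed, by (G1) each such $\gamma$ has a site $(i+1)$-adjacent to $v$, and two such sites in the same octant around $v$ are $(i+1)$-adjacent to each other.

So the left side is at least $J4^{i+1}|\mathcal F_i|$ for each $i$. Multiply by $2^{-i-1}$ and sum over $i$.
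\end{proof}

\subsection{Effective weights and tuning}\label{ss:eff}

Replace $\lambda$ by a complex variable $s_t$, $|s_t|\leq r$, on all vertical edges between layers $t$ and $t+1$. After summing \eqref{eq:model} over $\tau$, the logarithm of the weight of a coloring of $\T\times I$ is
\begin{equation}\label{eq:F0}
F_0^I(\sigma)=-Je(\sigma)+\sum_vp(\sigma_v)+\sum_u\log\E\prod_{t,t+1\in I}\bigl(1+s_t(\eta_t+b_{\sigma_{(u,t)}})(\eta_{t+1}+c_{\sigma_{(u,t+1)}})\bigr).
\end{equation}
Here the $\eta_t$ are independent, with mean $0$ and variance $1$.

Put $R_0\coloneqq0$ and $R_i\coloneqq2\ell_i$ for $i\geq1$. Put $\delta_i\coloneqq0.9^i$ and $a_i\coloneqq1+30\delta_i$, so that $a_i-a_{i+1}=3\delta_i$.

A \emph{term of scale $i$} is a finite set $X\subset\T\times\Z$ that meets at least two layers and is connected by steps of horizontal length at most $R_i$ and vertical length at most $1$. Its horizontal $R_i$-neighborhood is denoted by $X^+$.

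A \emph{potential of scale $i$} assigns to these terms, in a translation-covariant way, functions $\Phi_i(X;\sigma,s)$. Such a function depends only on $\sigma|_{X^+}$ and on the variables $s_t$ between layers of $X$. It is analytic in $s$ and real when all $s_t=\lambda$. We require, for every site $v$,
\begin{equation}\label{eq:norm}
\sum_{X\ni v}e^{a_i|X|}\sup_{\sigma,s}|\Phi_i(X;\sigma,s)|\leq\varepsilon_i.
\end{equation}
Given such potentials, write
\[
F_j^I(\sigma)\coloneqq-Je(\sigma)+\sum_vp(\sigma_v)+\sum_{i\leq j}\ \sum_{X\subset\T\times I}\Phi_i(X;\sigma,s).
\]
Let $E_j(w)$ be $L^{-2}F_j^I$, evaluated at the coloring whose layers are constant and spell $w$.

\begin{prop}[Effective weights]\label{p:eff}
For $p\in[-1,1]^{k-1}$ there are potentials $\Phi_0,\dots,\Phi_{j_L}$, continuous in $p$, such that $F_0^I$ is given by \eqref{eq:F0} and the following hold:
\begin{enumerate}
\item If $I$ is cut at the variable $s_t$ into a lower part $I'$ and an upper part $I''$, then
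\[
F_j^I=F_j^{I'}+F_j^{I''}+s_t\sum_{u\in\T}M_{j,u}^{\uparrow,I'}M_{j,u}^{\downarrow,I''}+O(s_t^2).
\]
Each factor $M$ is translation covariant and analytic, and it depends only on the colors and variables of its own slab.
\item $E_j$ is a stack energy. We denote its detuning by $\Theta_j$.
\item Let $j<j_L$, $|\Theta_j|\leq\ell_j^{-10}$, and all $s_t=\lambda$. Then for each $\sigma'\in\Omega_{j+1}$, the number $\exp F_{j+1}^I(\sigma')$ is the sum of $\exp F_j^I(\sigma)$ over those $\sigma\in\Omega_j$ that become $\sigma'$ when their $j$-islands are erased.
\end{enumerate}
\end{prop}

We first draw the consequences. A \emph{mark} is an event of one of the following two kinds, together with a cube and a number $q$:
\begin{itemize}
\item the event $\tau_v=1$, with the cube $\{v\}$ and $q=2\rho$;
\item the event that $v$ is the root of a $j$-island of $\sigma^j$, with the cube of radius $d_j$ about $v$ and $q=\varepsilon_{j+1}$.
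\end{itemize}
In the second case the cube contains $Q(\gamma)$.

\begin{prop}[Finite-volume estimates]\label{p:finite}
For each large $L$ there is $p_L\in[-1,1]^{k-1}$ such that the Gibbs measure $\mu_L$ on $\T\times\{1,\dots,L\}$, with free ends and chemical potentials $p_L$, has the following properties:
\begin{enumerate}
\item Any distinct marks of scales less than $j_L$ occur together with probability at most the product of their numbers $q$.
\item For each $j$, with penalties taken from $E_j$,
\[
\limsup_{L\to\infty}L^{-3}\log\mu_L\Bigl(\exp\Bigl(|W(\sigma^j)|+\tfrac12\sum_v\pen_v(\sigma^j)\Bigr)\Bigr)\leq3\ell_j^{-30}.
\]
\end{enumerate}
\end{prop}

Both propositions use the following comparison.

\begin{lemma}[Comparison with columns]\label{l:compare}
We have $\bigl|F_j^I(\sigma)+Je(\sigma)-\sum_uE_j(\sigma_u)\bigr|\leq C|W(\sigma)|$.
\end{lemma}

\begin{proof}
Let $\bar\sigma_u$ be the coloring all of whose columns equal $\sigma_u$. By horizontal covariance, the expression to be bounded is the sum over all terms of
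\[
\Phi_i(X;\sigma)-|X|^{-1}\sum_{(u,t)\in X}\Phi_i(X;\bar\sigma_u).
\]
This vanishes for $i=0$. For $i\geq1$, it vanishes unless some wall site is within distance $2R_i|X|$ of a site of $X$ in the same layer. By \eqref{eq:norm}, the total is at most
\[
2|W(\sigma)|\sum_{i\geq1}\sum_{n\geq1}(4R_in+1)^2e^{-n}\varepsilon_i\leq C|W(\sigma)|.\qedhere
\]
\end{proof}

\begin{proof}[Choice of $p_L$ and proof of Proposition~\ref{p:finite}~(ii), assuming Proposition~\ref{p:eff}]
The continuous map $p\mapsto p-\Theta_{j_L}(p)$ is $O(\lambda)$, by Proposition~\ref{p:sub}~(iv). By Brouwer's theorem it has a fixed point $p_L$ in $[-1,1]^{k-1}$, and there $\Theta_{j_L}=0$.

The functions $\varphi$ of $E_{i+1}$ and $E_i$ differ by at most $\varepsilon_{i+1}$. Hence, at $p_L$,
\[
|\Theta_j|\leq C\sum_{i>j}\varepsilon_i\leq\ell_j^{-30}\qquad(j\leq j_L).
\]
So Proposition~\ref{p:eff}~(iii) applies at every scale. The law of $\sigma^j$ under $\mu_L$ is therefore proportional to $\exp F_j$ on $\Omega_j$.

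Let $\kappa$ be the number $\kappa_k$ of $E_j$. Take constant layers that spell a piece of a typical coding, and use the past of this coding as $x^0$ in \eqref{eq:word}. This shows that the partition function is at least $\exp((\kappa-\ell_j^{-30})L^3-CL^2)$.

Let $\sigma\in\Omega_j$. Its candidates of scale less than $j$ are frozen, except for $o(L^3)$ of them near the top or the bottom. By Lemma~\ref{l:compare}, \eqref{eq:word}, and Lemma~\ref{l:frozen},
\[
F_j(\sigma)+|W(\sigma)|+\tfrac12\sum_v\pen_v(\sigma)\leq(\kappa+\ell_j^{-30})L^3+o(L^3)-\frac J3\sum_\gamma\fm_j(\gamma),
\]
where $\gamma$ runs over the $j$-components of $W(\sigma)$.

A coloring is determined by its wall sites, their colors, and one color for each layer without walls. By Lemma~\ref{l:mass}, the sum over $\sigma$ of $\exp(-\frac J3\sum_\gamma\fm_j(\gamma))$ is at most $k^L\exp(L^3e^{-\theta^22^j})$. Since $e^{-\theta^22^j}\leq\ell_j^{-30}$, statement~(ii) follows.
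\end{proof}

\subsection{The Peierls estimate}\label{ss:peierls}

Assume that $\Phi_0,\dots,\Phi_j$ have been constructed and that $E_j$ is a stack energy.

A \emph{pattern} $g$ is a $j$-connected set $\gamma$ with $|\gamma|<2^{j+1}$, together with a color on each of its sites. We write $X(g)$ for the skeleton of $\gamma$. The pattern is \emph{admissible} for $\sigma$ if there is a coloring $\sigma^g$ with these colors on $\gamma$ such that:
\begin{itemize}
\item $\gamma$ is a $j$-island of $\sigma^g$, and it contains no island of smaller scale;
\item erasing $\gamma$ from $\sigma^g$ gives $\sigma$.
\end{itemize}
The coloring $\sigma^g$ is then unique. Admissibility depends only on $\sigma$ in the horizontal $R_{j+1}$-neighborhood of $X(g)$.

Two patterns are \emph{compatible} if no site of one is $(j+1)$-adjacent to a site of the other. By (G2), a family $\Gamma$ of pairwise compatible admissible patterns can be inserted simultaneously, giving a coloring $\sigma^\Gamma$. Also by (G2), for $\sigma\in\Omega_{j+1}$ the map $\Gamma\mapsto\sigma^\Gamma$ is a bijection onto the set of colorings in $\Omega_j$ that erase to $\sigma$.

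For admissible $g$, let $\near_g(\sigma,s)$ be the part of $F_j(\sigma^g)-F_j(\sigma)$ that comes from $-Je$, from $p$, and from the terms with $X^+\subset N(\gamma)$.

Call a term of scale at most $j$ a \emph{link of $g$} if $X^+$ meets $Q(\gamma)$ and is not contained in $N(\gamma)$. A link crosses either the vertical or the horizontal margin of $N(\gamma)$, so $|X|\geq H_j/2$. By \eqref{eq:norm},
\begin{equation}\label{eq:links}
\sum_{\text{links of }g}\sup|\Phi_i(X)|\leq2|Q(\gamma)|(2R_j+1)^2e^{-H_j/2}\leq\tfrac12.
\end{equation}
By (G2), a term with $X^+\subset N(\gamma)$ is not affected by the other patterns of $\Gamma$. Therefore
\begin{equation}\label{eq:split}
F_j(\sigma^\Gamma)-F_j(\sigma)=\sum_{g\in\Gamma}\near_g(\sigma,s)+\sum_{\text{links of }\Gamma}\bigl(\Phi_i(X;\sigma^\Gamma,s)-\Phi_i(X;\sigma,s)\bigr),
\end{equation}
where each link is counted once.

\begin{lemma}[Peierls estimate]\label{l:peierls}
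If $|\Theta_j|\leq2\ell_j^{-10}$, then every admissible pattern satisfies $\near_g(\sigma,\lambda)\leq-J\fm_j(\gamma)/3$. Moreover, for each site $v$,
\begin{equation}\label{eq:peierls}
\sum_{g:\ v\in X(g)}e^{-J\fm_j(\gamma)/3}\,e^{\theta|X(g)|}\leq e^{-\theta^22^j}.
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be the set of layers of $N(\gamma)$, and let $w$ be the background word. The quantity $\near_g$ depends only on the colors in $N(\gamma)$. So we may work in $\T\times I$ and suppose that every column of $\sigma$ is $w$. By \eqref{eq:links} and Lemma~\ref{l:compare},
\[
\near_g(\sigma,\lambda)\leq1-(J/2-C)|\gamma|+\sum_u\bigl(E_j(\sigma^g_u)-E_j(w)\bigr).
\]

At most $d_j^2\leq\ell_j^{2.02}$ columns are modified, and $|I|\leq\ell_j^{0.01}$. A modified column agrees with $w$ outside the layers $[t_1,t_2]$. In particular, the penalties below $t_1$ agree. Since $\gamma$ is not frozen, $\pen_t(w)\leq C\ell_j^{-2.1}$ for $t\geq t_1$. By \eqref{eq:word},
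\[
E_j(\sigma^g_u)-E_j(w)\leq-\sum_{t\geq t_1}\pen_{(u,t)}(\sigma^g)+C|I|\ell_j^{-2.1}.
\]
The error terms of all modified columns add up to at most $1$.

Every candidate of scale $i<j$ in $\gamma$ is frozen. The sites selected for it in Lemma~\ref{l:frozen} lie in layers $t\geq t_1$ of $I$ and have $\dep\leq n_i\leq n_j$. So they lie in modified columns. That lemma now gives the first assertion.

By Lemma~\ref{l:mass} and $H_{j+1}\leq\frac32\theta^22^j$, we have $|X(g)|\leq11\theta^2\fm_j(\gamma)$. Exactly $|X(g)|$ translates of $g$ have $v$ in their skeleton. As $J=\theta^4$, Lemma~\ref{l:mass} yields \eqref{eq:peierls}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:finite}~(i), assuming Proposition~\ref{p:eff}]
Given all other variables, $\tau_v=1$ has probability at most $2\rho$. This takes care of the marks of the first kind.

Given $\sigma^{j+1}$, the family $\Gamma$ of $j$-islands of $\sigma^j$ has weight proportional to $\exp F_j((\sigma^{j+1})^\Gamma)$. By \eqref{eq:links}, \eqref{eq:split}, and Lemma~\ref{l:peierls}, adding a pattern to $\Gamma$ multiplies this weight by at most $e^{1-J\fm_j(\gamma)/3}$. By \eqref{eq:peierls}, any $n$ prescribed roots occur with conditional probability at most $\varepsilon_{j+1}^n$.

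Marks of larger scale are functions of $\sigma^{j+1}$. So we can condition successively, beginning with the smallest scale.
\end{proof}

\subsection{The inductive step}\label{ss:step}

We use the Koteck\'y--Preiss theorem \cite{KP86} in the following form. It is obtained by applying \cite[Theorem~1]{Ue04} to the weights $\bar w(P)e^{a|X(P)|}$, with the size function $\delta|X(P)|$.

\begin{lemma}[Cluster expansion]\label{l:KP}
Consider a finite polymer model in which each polymer $P$ has a nonempty set of sites $X(P)$ and a complex weight of modulus at most $\bar w(P)$. Suppose that incompatible polymers have sites in a common layer at distance at most $R$. Suppose also that for every site $v$,
\[
\sum_{P:\ v\in X(P)}\bar w(P)e^{(a+\delta)|X(P)|}\leq\varepsilon\leq\delta(2R+1)^{-2}.
\]
Then the partition function is the exponential of its absolutely convergent cluster series. Let $\Phi(X)$ be the sum of the cluster terms whose polymers have union $X$. Then $\sum_{X\ni v}e^{a|X|}\sup|\Phi(X)|\leq\varepsilon$, where the supremum is over all weights bounded by $\bar w$.
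\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:eff}]
\emph{Scale $0$.} Expand the product in \eqref{eq:F0}. The expectation becomes the partition function of disjoint vertical segments, where a segment with $n\geq2$ sites has weight of modulus at most $(2r)^{n-1}$. Lemma~\ref{l:KP}, with $R=0$, $a=31$, and $\delta=\varepsilon=1$, gives $\Phi_0$.

Statement~(i) follows by differentiating \eqref{eq:F0} at $s_t=0$. The two factors are the weighted averages of $\eta+b_\sigma$ at the top of the lower column and of $\eta+c_\sigma$ at the bottom of the upper column. For one layer they equal $b_a$ and $c_a$. For three layers, the coefficient of $s_1s_2$ is
\[
b_a\operatorname{Cov}(\eta+c_{a'},\eta+b_{a'})\,c_{a''}=b_ac_{a''}.
\]

\smallskip
\emph{Definition of $F_{j+1}$.} Let $\chi\coloneqq\max\{0,\min\{1,2-\ell_j^{10}|\Theta_j|\}\}$. For an admissible pattern, put
\[
w_g(\sigma,s)\coloneqq\chi\,e^{\near_g(\sigma,\lambda)}\prod_t(s_t/\lambda)^2,
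\]
where the product is over the variables between layers of $X(g)$. For other patterns, put $w_g\coloneqq0$. Note that $\near_g$ is evaluated at the physical coupling, where Lemma~\ref{l:peierls} applies.

We define $F^I_{j+1}$ by
\begin{equation}\label{eq:step}
\exp F_{j+1}^I(\sigma)=\sum_\Gamma\exp F_j^I(\sigma^\Gamma)\prod_{g\in\Gamma}w_g(\sigma,s)\,e^{-\near_g(\sigma,s)}.
\end{equation}
The sum runs over compatible families of admissible patterns whose skeletons lie in the slab. If $\chi=1$ and all $s_t=\lambda$, then each factor of the product equals $1$. This proves (iii).

\smallskip
\emph{Expansion.} Divide \eqref{eq:step} by $\exp F_j^I(\sigma)$ and use \eqref{eq:split}. For each link of $\Gamma$, write the exponential of its contribution as $1+f$, and expand the product. We have $|f|\leq7\sup|\Phi_i(X)|$.

Join each pattern to those of its links that were selected in the expansion, and call the resulting connected collections \emph{polymers}. The weight of a polymer is the product of its factors $w_g$ and $f$. Its set of sites is the union of its skeletons and links. Two polymers are incompatible if they contain incompatible patterns, or if one contains a link of a pattern of the other.

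The quotient $\exp(F_{j+1}^I-F_j^I)$ is exactly the partition function of these polymers. Two patterns that are incompatible, or a pattern and one of its links, have sites in a common layer at distance at most $R_{j+1}$.

Call patterns, and terms with $|X|\geq H_j/2$, \emph{nodes}. Give them the respective bounds $\bar w=\sup|w_g|$ and $\bar w=7\sup|\Phi_i(X)|$. For large $\theta$ we have $(r/\lambda)^2e^{31}\leq e^\theta$. Since $a_{j+1}+2\delta_j=a_j-\delta_j$, Lemma~\ref{l:peierls} and \eqref{eq:norm} give
\[
\sum_{\text{nodes with }v\in X}\bar w\,e^{(a_{j+1}+2\delta_j)|X|}\leq e^{-\theta^22^j}+14e^{-\delta_jH_j/2}\leq\varepsilon_{j+1}\leq\delta_j(2R_{j+1}+1)^{-2}.
\]
The second inequality holds because $\delta_jH_j=\theta^2\,1.35^j$, whereas $\log\ell_{j+1}=\theta\,1.25^{j+1}$.

Put $y\coloneqq\bar w\,e^{(a_{j+1}+\delta_j)|X|}$ for each node. By induction on the depth of a tree, the sum of $\prod y$ over the trees of nodes with a given root is at most
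\[
y\exp\bigl((2R_{j+1}+1)^2|X|\varepsilon_{j+1}\bigr)\leq y\,e^{\delta_j|X|},
\]
where $y$ and $X$ belong to the root. Every polymer containing $v$ has a spanning tree rooted at a node containing $v$. Hence the hypothesis of Lemma~\ref{l:KP} holds with $a=a_{j+1}$, $\delta=\delta_j$, $\varepsilon=\varepsilon_{j+1}$, and $R=R_{j+1}$.

That lemma gives $\Phi_{j+1}$ and the bound \eqref{eq:norm}. The polymer weights are local, translation covariant, analytic in $s$, continuous in $p$, and independent of the slab. The potential $\Phi_{j+1}$ inherits these properties.

\smallskip
\emph{Factorization.} Cut $I$ at $s_t$. A pattern whose skeleton crosses the cut contributes $O(s_t^2)$ to \eqref{eq:step}. Any other pattern involves only the colors and variables on its own side, and patterns on opposite sides are compatible. Insert (i) at scale $j$ into \eqref{eq:step}. Up to $O(s_t^2)$, the sums over the two sides separate, and we obtain (i) at scale $j+1$.

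The new factor $M_{j+1,u}^{\uparrow,I'}(\sigma)$ is the average of $M_{j,u}^{\uparrow,I'}(\sigma^\Gamma)$ with the weights of \eqref{eq:step} for the slab $I'$. The factor $M^\downarrow$ is obtained in the same way.

\smallskip
\emph{Stack energies.} When all layers are constant, the factors $M$ do not depend on $u$. So (i) gives Definition~\ref{d:stack}~(ii). The function $\varphi(w)$ is $L^{-2}$ times the sum of the terms that meet every layer of $w$, and so $|\varphi(w)|\leq\sum_i\varepsilon_i\leq2$. No skeleton fits in three layers, so Definition~\ref{d:stack}~(iii) follows from the computation at scale $0$. This proves (ii).
\end{proof}

\section{Gibbs states}\label{s:gibbs}

In this section, we pass to infinite volume and prove the main theorems. Choose a sequence $L\to\infty$ along which $p_L$ converges, and let $p$ be the limit. Translation-invariant Gibbs states for $p$ exist, and we first show that each of them has a stacking with law $\nu_\alpha$.

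\subsection{The stacking of an invariant state}

\begin{prop}[Stacking]\label{p:stack}
Let $\mu$ be a translation-invariant Gibbs state for $p$. Then the following hold:
\begin{enumerate}
\item Almost surely, $\sigma^j$ converges pointwise to a coloring with constant layers. The sequence $\bx$ of their colors has law $\nu_\alpha$.
\item For almost every $\bx$, the conditional measure $\mu_\bx\coloneqq\mu(\,\cdot\mid\bx)$ is a Gibbs state. Under $\mu_\bx$, any distinct marks occur together with probability at most the product of their numbers $q$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h$ be a local function and $m\geq1$. Let $h_L$ be the sum of those translates of $h$ by $m\Z^3$ that are supported in $\{1,\dots,L\}^3$. Invariant Gibbs states are equilibrium states. So the variational principle for the action of $m\Z^3$ \cite[Chapter~15]{Ge11} gives
\begin{equation}\label{eq:transfer}
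m^{-3}\mu(h)\leq\liminf_LL^{-3}\log\mu_L(e^{h_L}).
\end{equation}
Here we use that replacing $p_L$ by $p$, or changing the boundary condition, alters the logarithm of a partition function by $o(L^3)$.

Let $A$ be the intersection of finitely many distinct marks, and let $q_A$ be the product of their numbers. For large $m$, the translates of $A$ by $m\Z^3$ involve distinct marks. Take $h=b\one_A$ with $b>0$, and expand $e^{h_L}$ as a product of translates of $1+(e^b-1)\one_A$. Proposition~\ref{p:finite}~(i) and \eqref{eq:transfer} give
\[
b\,\mu(A)\leq\log\bigl(1+(e^b-1)q_A\bigr).
\]
Letting $b\to0$, we get $\mu(A)\leq q_A$.

In particular, $\mu(\sigma^{j+1}_v\neq\sigma^j_v)\leq(2d_j+1)^3\varepsilon_{j+1}$. This is summable in $j$, so $\sigma^j$ converges almost surely.

Next apply \eqref{eq:transfer} with $m=1$, together with Propositions~\ref{p:finite}~(ii) and~\ref{p:sub}~(ii). For all $j$ and $n$ we obtain
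\[
\mu\bigl(0\in W(\sigma^j)\bigr)+c(\lambda/2)^n\mu\bigl(\sigma^j\text{ has }\dep\leq n\text{ at }0\bigr)\leq3\ell_j^{-30}.
\]
Let $j\to\infty$. The limit coloring has no wall sites, and it has $\dep=\infty$ everywhere. Lemma~\ref{l:support} now gives (i).

The sequence $\bx$ is invariant under horizontal translations. Approximating an event of $\bx$ by local events and translating these horizontally to infinity shows that $\bx$ is tail measurable modulo $\mu$. Hence $\mu_\bx$ is almost surely a Gibbs state.

Let $S_M$ be the average of the translates of $\one_A$ by $me_1,\dots,Mme_1$. Then $\mu_\bx(S_M)=\mu_\bx(A)$. By Jensen's inequality and the bound already proved, for each fixed $n$,
\[
\int\mu_\bx(A)^n\,d\nu_\alpha\leq\mu(S_M^n)\leq q_A^n+O(1/M).
\]
Let $M\to\infty$ and then $n\to\infty$. This gives $\mu_\bx(A)\leq q_A$ almost surely, and there are only countably many events $A$.
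\end{proof}

\subsection{Uniqueness and absence of Bragg peaks}

Let $\mu_\bx$ and $\mu'_{\bx'}$ be two conditional measures as in Proposition~\ref{p:stack}~(ii). They may come from different parameters $(\alpha,p)$ and $(\alpha',p')$. Sample $\xi$ and $\xi'$ from them independently. Let $U$ be the union of the cubes of all marks that occur in either sample. At a site $(u,t)\notin U$, the two spins are $(\bx_t,0)$ and $(\bx'_t,0)$.

\begin{lemma}[No percolation of marks]\label{l:perc}
For $n\geq0$, the probability that a nearest-neighbor path in $U$ joins $0$ to a site at distance $n$ is at most $10^4\rho(1+n)^{-4}$.
\end{lemma}

\begin{proof}
Such a path yields a chain of distinct occurring marks. The first cube contains $0$, and consecutive cubes meet or are adjacent. If their sides are $D_1,\dots,D_m$, then $1+n\leq\prod(D_i+1)$.

There are at most $(D_1+1)^3$ positions for the first cube. Given the $i$-th cube, there are at most $(D_i+1)^3(D_{i+1}+1)^3$ positions for the next. By Proposition~\ref{p:stack}~(ii), the probability is at most $(1+n)^{-4}\sum_{m\geq1}S^m$, where
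\[
S\coloneqq2\Bigl(2^{10}\cdot2\rho+\sum_j(2d_j+2)^{10}\varepsilon_{j+1}\Bigr)\leq5000\rho\leq\tfrac12.\qedhere
\]
\end{proof}

Fix a local function $f$. Let $\mathcal C$ be the union of those connected components of $\{v:\xi_v\neq\xi'_v\}$ that meet the support of $f$. When $\mathcal C$ is finite, the \emph{swap} exchanges $\xi$ and $\xi'$ on $\mathcal C$. It is an involution that preserves $\mathcal C$ and changes the sign of $f(\xi)-f(\xi')$.

The two samples agree on the outer boundary of $\mathcal C$. So, by the Gibbs property on each possible value of $\mathcal C$, the swap multiplies probabilities by
\begin{equation}\label{eq:swap}
\mathcal R=\exp\sum_{v\in\mathcal C}\bigl((p-p')(\sigma'_v)-(p-p')(\sigma_v)\bigr).
\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{t:A}]
Let $\mu$ and $\mu'$ be invariant Gibbs states for $p$. Draw $\bx$ from $\nu_\alpha$, and take $\bx'=\bx$. All disagreements lie in $U$, so $\mathcal C$ is almost surely finite by Lemma~\ref{l:perc}. By \eqref{eq:swap}, the swap preserves the joint law.

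A bounded tail function $h$ is not changed by the swap. Hence
\[
\E\bigl[(f(\xi)-f(\xi'))\,h(\xi)\bigr]=0.
\]
Taking $h=1$ gives $\mu=\mu'$, which is (i).

For general $h$, the identity says that $\mu(fh)=\mu(\mu(f\mid\bx)h)$. Since local functions are dense in $L^2(\mu)$, it follows that $h=\mu(h\mid\bx)$. With Proposition~\ref{p:stack}, this proves (ii).

Let $f_v$ be the translate of $f$ by $v$. The covariance in (iii) equals
\[
\tfrac12\,\E\Bigl[(f(\xi)-f(\xi'))\,\overline{(f_v(\xi)-f_v(\xi'))}\Bigr].
\]
On the event that $\mathcal C$ misses the support of $f_v$, the swap changes the sign of the integrand. The complementary event has probability $O(|v|^{-4})$ by Lemma~\ref{l:perc}. This proves (iii).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t:B}]
Split a local function $f$ into its mean, the function $\mu(f\mid\bx)-\mu(f)$, and the function $f-\mu(f\mid\bx)$. These three parts lie in orthogonal invariant subspaces, so their spectral measures add.

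The second part has a spectral measure carried by the vertical axis. This measure has no atoms, because $T_\alpha$ is weakly mixing. The third part has summable covariances by Theorem~\ref{t:A}~(iii), so its spectral measure has a continuous density. Local functions are dense, and therefore the only eigenfunctions are the constants. This proves (ii).

By Lemma~\ref{l:perc} with $n=0$ and the smallness of $\rho$, we have $\mu_\bx(\sigma_0=\bx_0)>1/2$. So $\mu_\bx(\sigma_0=a)$ is not a constant function of $\bx$. This proves (iii).

Let $\tilde\mu$ be a Gibbs state invariant under $m\Z^3$. The average of its translates is $\mu$, so $\tilde\mu$ has a density with respect to $\mu$. This density is invariant under $m\Z^3$, hence constant by (ii). So $\tilde\mu=\mu$.

By Theorem~\ref{t:A}~(ii), the extremal decomposition of $\mu$ is $\int\mu_\bx\,d\nu_\alpha$, and $\nu_\alpha$ has no atoms. Thus $\mu$ is not a pure phase, and (i) follows.
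\end{proof}

\subsection{Compositions}\label{ss:comp}

\begin{proof}[\bf Proof of Theorem~\ref{t:C}]
Let $\Delta_*\subset\Delta$ be the set of full measure to which Theorem~\ref{t:B} applies. Take $\alpha,\alpha'\in\Delta_*$, with the chemical potentials $p,p'$ constructed above, states $\mu,\mu'$, and compositions $\mathbf d,\mathbf d'$. We will show that
\begin{equation}\label{eq:lip}
|\alpha-\alpha'|\leq C_J\,|\mathbf d-\mathbf d'|,
\end{equation}
with $C_J$ independent of $\alpha$ and $\alpha'$. Then $\Delta_*$ is a Lipschitz image of the set of compositions, and so that set is not null.

We first bound $|p-p'|$. Given the spins on the odd sublattice, the even spins are independent, and each color has probability bounded below, uniformly for $p\in[-1,1]^{k-1}$. The Hessian in $p$ of the finite-volume pressure is the covariance matrix of the color counts, divided by the volume. It is therefore at least $c_J$ times the identity, for some $c_J>0$. So the pressure is strongly convex on this cube. The vectors $\mathbf d$ and $\mathbf d'$ are subgradients at $p$ and $p'$, which gives
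\begin{equation}\label{eq:convex}
c_J|p-p'|\leq k\,|\mathbf d-\mathbf d'|.
\end{equation}

Now let $z$ be uniform in $[0,1)$, and let $\bx,\bx'$ be its codings under $T_\alpha,T_{\alpha'}$. Let $n(z)$ be the least $|t|$ with $\bx_t\neq\bx'_t$. As long as the codings agree, the two orbits drift apart by at most $k|\alpha-\alpha'|$ per step. A first mismatch thus requires the $T_\alpha$-orbit to come within $k(n(z)+1)|\alpha-\alpha'|$ of an endpoint of some $I_a$ or $T_\alpha(I_a)$. Since $T_\alpha$ preserves Lebesgue measure,
\begin{equation}\label{eq:mismatch}
\operatorname{Leb}\{z:n(z)\leq n\}\leq8k^2(n+1)^2|\alpha-\alpha'|.
\end{equation}

Given $z$, sample $\xi$ and $\xi'$ from $\mu_\bx$ and $\mu'_{\bx'}$. For $a<k$ and $f\coloneqq\one[\sigma_0=a]$,
\[
(\mathbf d_a-\alpha_a)-(\mathbf d'_a-\alpha'_a)=\int_0^1\E\bigl[f(\xi)-f(\xi')-\one[\bx_0=a]+\one[\bx'_0=a]\ \big|\ z\bigr]\,dz.
\]
If $n(z)=0$, the expression in the bracket vanishes unless $0\in U$. So the integrand is $O(\rho)$.

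Suppose that $n(z)=n\geq1$. In the layers $|t|<n$, all disagreements lie in $U$. By Lemma~\ref{l:perc}, the set $\mathcal C$ leaves these layers with probability at most $10^4\rho n^{-4}$. Let $G$ be the complementary event. It is invariant under the swap, and Lemma~\ref{l:perc} gives $\E[|\mathcal C|;G]\leq C$. By \eqref{eq:swap} and the inequality $|1-\mathcal R|\leq(1+\mathcal R)|\log\mathcal R|$,
\[
\bigl|\E[f(\xi)-f(\xi');G]\bigr|\leq\tfrac12\E\bigl[|1-\mathcal R|;G\bigr]\leq\E\bigl[|\log\mathcal R|;G\bigr]\leq C|p-p'|.
\]

Integrate over $z$, using \eqref{eq:mismatch} and $\sum_{n\geq1}(n+1)^2n^{-4}<\infty$. We obtain
\[
|\alpha-\alpha'|\leq k|\mathbf d-\mathbf d'|+O(\rho)|\alpha-\alpha'|+C|p-p'|.
\]
For small $\rho$, the middle term is absorbed by the left side. Together with \eqref{eq:convex}, this proves \eqref{eq:lip}.
\end{proof}

\end{document}
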